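\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{say}[theorem]{}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fo}{\mathfrak o}
\newcommand{\ext}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Imag}{Im}

\title{Complex manifolds with trivial Dolbeault cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}
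\subjclass[2020]{32E10, 32C35, 32M05, 55N25}
\keywords{Stein manifold, Dolbeault cohomology, Cousin group}

\begin{document}

\begin{abstract}
In every dimension $n\geq 20$ we construct a complex manifold that has the
Dolbeault cohomology of a point. This gives a negative answer to a question
of Serre. In higher dimensions such a manifold can even be swept out by
compact complex tori.
\end{abstract}

\maketitle

\section{Introduction}

By Cartan's Theorem B, a Stein manifold $Y$ satisfies
\begin{equation}\tag{$*$}
H^q(Y,\Omega^p_Y)=0\quad\text{for all } p\geq 0 \text{ and } q>0.
\end{equation}
In 1953 Serre asked whether a complex manifold that satisfies $(*)$ has to be
Stein; see \cite{Ser53} and the introduction of \cite{Zha05}. Earlier work
on this question goes in two directions.

$\bullet$ The answer is positive for open subsets of Stein manifolds, where
the case $p=0$ is already enough \cite{Ser53, Lau66}. Laufer also shows that
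each Dolbeault group of such an open set is zero or infinite dimensional
\cite{Lau75}.

$\bullet$ Peternell studies $(*)$ for complex surfaces \cite{Pet91}. The
analogous condition for the Zariski topology is treated by Mohan Kumar for
surfaces \cite{Kum93} and by Zhang for threefolds \cite{Zha05}. A basic step
in this approach is to exclude compact subvarieties. By a theorem of Norguet
and Siu \cite{NS77}, $(*)$ excludes compact subvarieties of dimension $q>0$
provided that $H^{q+1}(Y,\mathcal F)=0$ for every coherent sheaf $\mathcal F$.

We show that in general $(*)$ implies neither the existence of holomorphic
functions nor the absence of compact subvarieties. Say that a connected
complex manifold $Y$ has \emph{trivial Dolbeault cohomology} if
$H^0(Y,\cO_Y)=\C$ and $H^q(Y,\Omega^p_Y)=0$ for $(p,q)\neq(0,0)$. All our
manifolds are Hausdorff and second countable.

\begin{theorem}\label{main.thm}
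For every $n\geq 20$ there is a connected complex manifold of dimension $n$
with trivial Dolbeault cohomology. It satisfies $(*)$ and it is not Stein.
\end{theorem}

\begin{theorem}\label{tori.thm}
Let $E$ be an elliptic curve, $l\geq 3$ and $n\geq 40+l$. There is a
connected complex manifold $Y$ of dimension $n$ with trivial Dolbeault
cohomology such that every point of $Y$ lies on a submanifold isomorphic
to $E^l$.
\end{theorem}

In (\ref{model}) we attach to integers $k,l,N$ a commutative complex Lie
group $Z$ of dimension $2k+l+N$ and a countable group $G$ that acts on $Z$ by
affine maps. The action is far from proper. Our manifolds are finite
dimensional substitutes for the homotopy quotient of $Z$ by $G$, and their
construction has an analytic and a topological half. The analytic half is
the following.

\begin{proposition}\label{real.prop}
Let $Q$ be a countable, connected CW complex with $2\dim Q\leq k$ and let
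$\pi_1(Q)\to G$ be a homomorphism. Then there is a connected complex manifold
$Y$ with $\dim Y=\dim Z$ such that
\begin{enumerate}
\item for every $p$ there is a spectral sequence
$$
H^a\bigl(Q,H^b(Z,\Omega^p_Z)\bigr)\Rightarrow H^{a+b}(Y,\Omega^p_Y),
$$
\item every point of $Y$ lies on a submanifold isomorphic to $E^l$.
\end{enumerate}
\end{proposition}

No convexity is needed here, because $Z$ has a Cousin group as a factor. The
topological half supplies a complex $Q$ whose dimension does not depend
on $k$.

\begin{theorem}\label{acyclic.thm}
Set $D=3$ if $l=0$ and $D=7$ if $l\geq 3$. Assume that $N>D$. Then there are
a countable, connected CW complex $Q$ of dimension $\leq D+1$ and a
homomorphism $\pi_1(Q)\to G$ such that
$$
H^a\bigl(Q,H^b(Z,\Omega^p_Z)\bigr)=
\begin{cases}\C&\text{if } a=b=p=0,\\ 0&\text{otherwise.}\end{cases}
$$
\end{theorem}

Several of the ingredients are known. Vogt \cite{Vog83} proved that the
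Dolbeault cohomology of a Cousin group is finite dimensional under a
Diophantine condition. Otiman and Toma \cite{OT21} extended this to convex
domains in Cousin groups, including the groups attached to number fields in
\cite{OT05}. Our Lemma \ref{local.lem} is a variant of these results. The use
of monodromy to eliminate holomorphic functions goes back to the non-Stein
bundles of Skoda \cite{Sko77} and C\oe ur\'e--Loeb \cite{CL85}. Lemma
\ref{trunc.lem} combines Eilenberg's swindle with cell attachments in the
style of Quillen's plus construction; see \cite{Ye11} for versions of the
latter with coefficients.

\begin{say}[The K\"ahler case]
Our examples are not K\"ahler. Indeed, $H^2(Y,\C)=0$ by the Fr\"olicher
spectral sequence, so a K\"ahler form would be exact. By construction, $Y$
contains a compact real torus with a translation invariant field of complex
tangent lines. Averaging over this torus would give an invariant, exact
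$2$-form that is positive on these lines, but an invariant exact form on a
torus is zero. Thus we do not answer Serre's question for K\"ahler manifolds.
We also say nothing about dimensions below $20$.
\end{say}

\section{Manifolds modeled on Cousin groups}

\begin{say}[The model]\label{model}
Fix an elliptic curve $E=\C/\Lambda_E$ and integers $k,N\geq 3$ and $l$, where
$l=0$ or $l\geq 3$. Let $\fo=\Z[\sqrt[3]{2}]$, let $\rho:\fo\to\R$ be its real
embedding and let $\sigma,\bar\sigma:\fo\to\C$ be the other two. Let
$V=\C^{k+l}\times\C^k$, with coordinates $(z,s)$. We embed
$\Lambda=\fo^k\oplus\Lambda_E^l$ into $V$ by
$$
(\alpha,e)\mapsto (z,s)=\bigl((\sigma(\alpha),e),\ \rho(\alpha)\bigr).
$$
The image is a lattice in the real subspace $\Lambda_\R=\{\Imag s=0\}$. Set
$$
T=\Lambda_\R/\Lambda,\qquad B=\C^N/\Z^N\cong(\C^*)^N,\qquad
Z=(V/\Lambda)\times B.
$$
Write $w$ for the coordinates on $\C^N$, and put $x=\Imag s$ and $y=\Imag w$.
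Then $(x,y):Z\to\R^k\times\R^N$ is a principal bundle under the compact torus
$K=T\times(\R^N/\Z^N)$. Note that $K$ contains the complex subgroup $E^l$.

The following groups act on $Z$.
\begin{enumerate}
\item $L=L_1\times L_2\times L_3$, where
$L_1=\{g\in\GL_k(\fo):\det g=\pm1\}$, $L_2=\GL_l(\Z)$ and $L_3=\GL_N(\Z)$.
The group $L_1$ acts through $\sigma$ on $z_1,\dots,z_k$ and through $\rho$ on
$s$. The group $L_2$ acts on the remaining $z_j$, and $L_3$ acts on $w$.
\item $U=\Hom(\Z^N,\Lambda)$. We extend $u\in U$ to a $\C$-linear map
$\C^N\to V$ and let it act by $(v,w)\mapsto(v+u(w),w)$.
\item $\Gamma$, a second copy of $\Lambda\oplus\Z^N$. An element $\gamma$ acts
as the translation by $\sqrt2\,\gamma\in K$.
\end{enumerate}
Together they give a holomorphic action of
$$
G=\cN\rtimes L,\quad\text{where}\quad \cN=\Gamma\rtimes U.
$$
The group $\cN$ is nilpotent and $\Gamma$ is normal in $G$. The action descends
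to a linear action on $Z/K=\R^k\times\R^N$. The subspace $\R^k$ is invariant.
The group $G$ acts on it through $\rho:L_1\to\GL_k(\R)$, and on the quotient
$\R^N$ through $L_3$.

The functions $z_j,s_j,\bar z_j$ form a basis of
$\Lambda^\vee=\Hom(\Lambda,\C)$. This gives an $L$-invariant decomposition
$$
\Lambda^\vee=\Theta\oplus H,\qquad
\Theta=\langle z_j,s_j\rangle,\quad H=\langle\bar z_j\rangle .
$$
Set $F=\langle w_1,\dots,w_N\rangle$. We identify linear functions with their
differentials, so $\Theta\oplus F$ is the $G$-module of constant holomorphic
$1$-forms on $Z$. Let $G$ act on $H$ through $L$ and set
$$
W=\ext^\bullet(\Theta\oplus F)\otimes\ext^\bullet H.
$$
Filtering by the number of factors from $F$, we get a $G$-invariant filtration
of $W$ whose associated graded module is
$$
W^{ss}=\ext^\bullet\Hom(\Lambda\oplus\Z^N,\C),
$$
with $G$ acting through $L$. As $L$-modules, $W$ and $W^{ss}$ are isomorphic.
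\end{say}

Let $O$ be a real manifold of dimension $k$. Call a smooth map
$\xi:O\times\R^N\to\R^k$ \emph{admissible} if $\xi(\,\cdot\,,y)$ is an
immersion for every $y$. For such a map set
$$
Y_\xi=\bigl\{(o,\zeta)\in O\times Z:\ x(\zeta)=\xi(o,y(\zeta))\bigr\}.
$$
This is a principal $K$-bundle over $O\times\R^N$, and the projection
$Y_\xi\to Z$ is a local diffeomorphism. We give $Y_\xi$ the induced complex
structure. Its cohomology does not depend on the shape of $\xi$.

\begin{lemma}\label{local.lem}
As a $G$-module, $\bigoplus_{p,b}H^b(Z,\Omega_Z^p)\cong\cO(B)\otimes W$, where
$p$ and $b$ are the degrees in the two factors of $W$. If $O$ is diffeomorphic
to $\R^k$ and $\xi$ is admissible, then the pull-back maps
$H^b(Z,\Omega^p)\to H^b(Y_\xi,\Omega^p)$ are isomorphisms.
\end{lemma}

\begin{proof}
The elements of $\cO(B)\otimes W$ are $\bar\partial$-closed forms on $Y_\xi$.
We claim that they map bijectively onto the Dolbeault cohomology. Since
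$\Omega^p$ is trivialized by constant forms, we may assume that $p=0$. The
Dolbeault complex is then the Koszul complex of the commuting operators
$\partial/\partial\bar z_j$, $\partial/\partial\bar s_j$,
$\partial/\partial\bar w_j$ on $C^\infty(Y_\xi)$. It is the sum of two
subcomplexes, one with $T$-invariant coefficients and one whose coefficients
have mean zero on each $T$-orbit.

The operator $\square=\sum_j\partial^2/\partial z_j\partial\bar z_j$ acts on
both. It is homotopic to zero, a homotopy being
$\sum_j(\partial/\partial z_j)\,\iota_{\partial/\partial\bar z_j}$, and it
differentiates only along the $T$-orbits. The characters of $T$ are the
functions $e^{2\pi i m}$ with $m\in\Hom(\Lambda,\Z)$. Write
$$
m=\sum_j(m_jz_j+\bar m_j\bar z_j)+\sum_j m'_js_j .
$$
Then $\square$ multiplies $e^{2\pi im}$ by $-4\pi^2\sum_j|m_j|^2$. For $j>k$
the number $m_j$ lies in a fixed lattice of $\C$. For $j\leq k$ we have
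$m_j=\sigma(\beta_j)$ and $m'_j=\rho(\beta_j)$, where $\beta_j$ lies in the
dual of $\fo$ under the trace form. If $\beta_j\neq0$, then $|m_j|^2|m'_j|$ is
the absolute value of the norm of $\beta_j$, so it is bounded away from $0$.
Hence there is a $c>0$ such that
$$
\sum_j|m_j|^2\geq c/|m|\quad\text{for all } m\neq0.
$$
Dividing the Fourier coefficients of a smooth function by these numbers
preserves their rapid decay. So $\square$ is bijective on the second
subcomplex, which is therefore acyclic.

The $T$-invariant functions are the functions on $Y_\xi/T=O\times B$, where
$(x,w)$ are local coordinates. On them $\partial/\partial\bar z_j=0$ and
$\partial/\partial\bar s_j=\frac i2\,\partial/\partial x_j$. Thus the first
subcomplex is $\ext^\bullet H$ tensored with the global sections of the Koszul
complex of $\partial/\partial x_j$, $\partial/\partial\bar w_j$. By the
Poincar\'e and Dolbeault lemmas, the latter is a fine resolution of the
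inverse image sheaf $\mathrm{pr}_B^{-1}\cO_B$. Since $O\cong\R^k$, this sheaf
has the same cohomology as $\cO_B$. As $B$ is Stein, the claim follows.

The claim also applies to $Z$, which is the case $O=\R^k$ and $\xi(o,y)=o$.
This proves the second assertion. For the first, note that an element of $U$
changes $d\bar z_j$ by a linear combination of the forms
$d\bar w_j=\bar\partial(-2iy_j)$, and these are $\bar\partial$-exact on $Z$.
\end{proof}

Next we produce equivariant admissible maps.

\begin{lemma}\label{develop.lem}
Let $Q$ and $\pi=\pi_1(Q)\to G$ be as in (\ref{real.prop}). Then there are a
real $k$-manifold $M$, homotopy equivalent to $Q$, and an admissible map
$\xi:\tilde M\times\R^N\to\R^k$ on its universal cover such that
$(o,y)\mapsto(\xi(o,y),y)$ is $\pi$-equivariant.
\end{lemma}

\begin{proof}
Let $\cE$ be the flat $\R^k$-bundle on $Q$ given by
$\pi\to L_1\to\GL_k(\R)$. We first thicken $Q$ to a manifold with tangent
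bundle $\cE$, by the standard argument (cf.\ \cite{Wal66}). We may assume that
$Q$ has one vertex. Write it as an increasing union of finite subcomplexes
$Q_i$, adding one cell at a time. Suppose that $M_i\simeq Q_i$ is a compact
$k$-dimensional handlebody, with one handle for each cell, together with an
isomorphism $TM_i\cong\cE$. Let the next cell have dimension $j$.

Since $2\dim Q\leq k$, the attaching map $S^{j-1}\to M_i$ can be moved off the
cores of the handles and made an embedding into $\partial M_i$. Along this
sphere, $TM_i$ contains the trivial bundle $TS^{j-1}\oplus\R=\R^j$. Using the
trivialization of $\cE$ over the cell, we get a map from $S^{j-1}$ to the
Stiefel manifold of $j$-frames in $\R^k$. It is null-homotopic since
$2j\leq k$. A null-homotopy gives a normal framing for which the isomorphism
$TM_i\cong\cE$ extends over the corresponding $j$-handle. We obtain $M_{i+1}$
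by adding an external collar and this handle. Set $M=\bigcup_iM_i$.

An equivariant map $\xi$ is a section of an affine $\R^k$-bundle over
$(\tilde M\times\R^N)/\pi$. We construct an admissible one over each $M_i$ in
turn, in such a way that its differential along $\tilde M$ is homotopic,
through equivariant isomorphisms, to the chosen isomorphism $TM\cong\cE$.

To cross a collar, extend $\xi$ smoothly in any way. The extension is
admissible on a neighborhood of the part over $M_i$, whose width may depend on
$y$. Compress the collar into this neighborhood by a smooth map that keeps $y$
fixed, is an embedding for each $y$, and is the identity over $M_i$. Composing
with this map gives an admissible extension.

Over a handle, all our flat bundles are trivial. There we have to extend a
family of immersions into $\R^k$, parametrized by $y\in\R^N$, from a collar of
the attaching region to the handle. The index of the handle is less than $k$,
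so (\ref{SH.thm}) applies. Since being an immersion is an open condition, the
resulting family can be made smooth in $y$ without changing it over $M_i$.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Proposition \ref{real.prop}]
Take $M$ and $\xi$ from (\ref{develop.lem}). The diagonal action of $\pi$ on
$\tilde M\times Z$ preserves $Y_\xi$ and is holomorphic on it. The action is
free and properly discontinuous, because it is so on $\tilde M$. Thus
$Y=Y_\xi/\pi$ is a connected complex manifold of dimension $\dim Z$, with a
map $f:Y\to M$.

The preimage of a ball in $M$ is a manifold of the type considered in
(\ref{local.lem}). Hence $R^bf_*\Omega^p_Y$ is the locally constant sheaf
associated with the $\pi$-module $H^b(Z,\Omega^p_Z)$, and (1) is the Leray
spectral sequence of $f$. The orbits of $E^l\subset K$ are complex
submanifolds of $Y_\xi$. Each lies over a single point of $\tilde M$, so it
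embeds into $Y$. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{acyclic.thm}]
Let $\cO_0\subset\cO(B)$ be the space of functions whose Fourier series has no
constant term. By (\ref{local.lem}), the coefficient module is the direct sum
of the $G$-modules $W$ and $\cO_0\otimes W$. In Steps 1--4 we find a complex
of dimension $\leq D+1$ that works for $W$. In Step 5 we correct it so that it
also works for $\cO_0\otimes W$. We use the notation of (\ref{coeff}).

\smallskip
{\it Step 1: Removing the cohomology of $L$.}
Consider the rational $L$-module
$$
W_0=\ext^\bullet\Hom(\Gamma\oplus U\oplus\Lambda\oplus\Z^N,\Q),
$$
and let $R_0$ be the image of $\Q[L]$ in $\End(W_0)$. By (\ref{margulis.thm}),
$R_0$ is semisimple and $H^1(L,W_0)=0$. Apply (\ref{trunc.lem}) with $d=1$ to
a countable classifying space of $L$. We get a countable, connected complex
$X_L$ and a surjection $\pi_1(X_L)\to L$ such that $X_L$ has no higher
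cohomology with coefficients in any $R_0$-module.

The group $\cN$ is a lattice in $\cN_\R=(\Gamma\otimes\R)\rtimes(U\otimes\R)$.
Let $\fn$ be the complexified Lie algebra of $\cN_\R$. Set
$$
\pi=\cN\rtimes\pi_1(X_L)\qquad\text{and}\qquad
X=(\tilde X_L\times\cN_\R)/\pi .
$$
Then $\pi_1(X)=\pi$ maps onto $G$, and $X\to X_L$ is a bundle of compact
nilmanifolds. We regard $X$, up to homotopy, as a countable CW complex. By
(\ref{nomizu.thm}), $H^\bullet(\cN,W)$ is a subquotient of the $L$-module
$\ext^\bullet\fn^*\otimes W\cong W_0\otimes\C$, so it is an $R_0$-module. The
same holds for $W^{ss}$. The Leray spectral sequence now gives
$$
H^a(X,W)=H^a(\fn,W)^L\qquad\text{and}\qquad
H^a(X,W^{ss})=H^a(\fn,W^{ss})^L .
$$

\smallskip
{\it Step 2: The invariants of $L_3$.}
We claim that for $a<N$ there are isomorphisms of $L_1\times L_2$-modules
\begin{equation}\label{koszul.eq}
H^a(\fn,W)^{L_3}\cong\ext^\bullet H\otimes\Sym^aH,\qquad
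H^a(\fn,W^{ss})^{L_3}\cong\ext^\bullet\Lambda^\vee\otimes\Sym^a\Lambda^\vee .
\end{equation}
Let $(\varphi_i)$ be the basis $z_j,s_j,\bar z_j$ of $\Lambda^\vee$. The
complex $\cA=\ext^\bullet\fn^*\otimes W$ is an exterior algebra. Its
generators of cohomological degree $0$ are the $\varphi_i$ and the $w_j$. Its
generators of degree $1$ are the corresponding coordinates $\psi_i$ and $t_j$
on $\Gamma=\Lambda\oplus\Z^N$, and the coordinates
$u_{ij}:u\mapsto\varphi_i(u(e_j))$ on $U$, where $(e_j)$ is the standard basis
of $\Z^N$. Set
$$
c_i=\sum_ju_{ij}w_j\qquad\text{and}\qquad c'_i=\sum_ju_{ij}t_j .
$$
These elements are central, of cohomological degrees $1$ and $2$. Up to signs,
the differential is the derivation given by
$$
d\psi_i=c'_i\ \text{ for all } i,\qquad
d\varphi_i=c_i\ \text{ for }\varphi_i\in\Theta,
$$
and by zero on the other generators. For $W^{ss}$ the only change is that
$d\varphi_i=0$ for all $i$.

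Give $t_j$ and $w_j$ the weight $1$, give $u_{ij}$ the weight $-1$, and give
the other generators the weight $0$. The differential preserves weights. The
Zariski closure of $L_3$ in $\GL_N(\C)$ is the group of matrices of determinant
$\pm1$. It contains the scalar $2N$-th roots of unity, so the weight of a
homogeneous $L_3$-invariant is divisible by $2N$. In cohomological degree $<N$
all weights lie strictly between $-N$ and $2N$. So we may replace $\cA^{L_3}$
by its summand of weight $0$, which is the algebra of $\GL_N(\C)$-invariants.

By (\ref{fft.lem}), in degrees $\leq N$ this algebra coincides with
$$
\ext^\bullet\langle\psi_i\rangle\otimes\C[c'_i]\otimes
\ext^\bullet\langle\varphi_i\rangle\otimes\C[c_i].
$$
Each pair $(\psi_i,c'_i)$ generates a Koszul complex with cohomology $\C$. In
the case of $W$, so does each pair $(\varphi_i,c_i)$ with
$\varphi_i\in\Theta$. The remaining generators give (\ref{koszul.eq}).

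\smallskip
{\it Step 3: The invariants of $L_1\times L_2$.}
The three embeddings of $\fo$ make $\SL_k(\fo)$ a Zariski dense subgroup of
$\SL_k(\C)^3$. Let $P_\sigma,P_{\bar\sigma},P_\rho$ be the duals of the
standard representations of the three factors, and let $P_E$ be the dual of
the standard representation of $L_2$. Then
$$
H=P_{\bar\sigma}\oplus P_E,\qquad
\Lambda^\vee=P_\sigma\oplus P_{\bar\sigma}\oplus P_\rho\oplus P_E\oplus P_E .
$$
The functor $P\mapsto\ext^\bullet P\otimes\Sym^\bullet P$ turns direct sums
into tensor products. By (\ref{inv.lem}.1), for a single copy of one of our
four representations, the nonconstant homogeneous invariants of the special
linear group have symmetric degree $\leq1$, and they change sign under a
matrix of determinant $-1$. Hence the only invariants of $L_1\times L_2$ in
$\ext^\bullet H\otimes\Sym^\bullet H$ are the constants.

For $P_\sigma\oplus P_{\bar\sigma}\oplus P_\rho$, a product of three such
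invariants is fixed by $L_1$ only if an even number of them are nonconstant.
So its symmetric degree is at most $2$. If $l\geq3$, then $P_E\oplus P_E$
contributes symmetric degree at most $4$ by (\ref{inv.lem}.2). In both cases
the total is less than $D$. Since $D<N$, Steps 1 and 2 give
\begin{equation}\label{X.eq}
H^0(X,W)=\C,\qquad H^a(X,W)=0\ \text{ for } 0<a<D,\qquad H^D(X,W^{ss})=0 .
\end{equation}

\smallskip
{\it Step 4: Truncation.}
Let $R$ be the image of $\Q[\pi]$ in the endomorphisms of
$\ext^\bullet\Hom(\Lambda\oplus\Z^N,\Q)$. It is semisimple by
(\ref{margulis.thm}), and $W^{ss}$ is a faithful $R$-module. So
$H_D(X;R)=0$ by (\ref{X.eq}). Apply (\ref{trunc.lem}) with $d=D$ to get
$X'\to X$ with $\dim X'\leq D+1$ and $\pi_1(X')=\pi$.

For every $R$-module $J$ we have $H^a(X',J)=0$ for $a\geq D$ and
$H^a(X,X';J)=0$ for $a\leq D$. Both statements are preserved by extensions of
$\pi$-modules, so they hold for $J=W$. With (\ref{X.eq}), this shows that
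$H^\bullet(X',W)=\C$, spanned by $1\in W$ in degree $0$.

\smallskip
{\it Step 5: Removing the functions on $B$.}
Let $\gamma_1,\dots,\gamma_N$ be the standard basis of $\Z^N\subset\Gamma$ and
set
$$
\Delta=\sum_j\bigl(2-\gamma_j-\gamma_j^{-1}\bigr)\in\Z[\Gamma].
$$
For $0\neq m\in\Z^N$, it multiplies the function $e^{2\pi i\,m\cdot w}$ by
$$
4\sum_j\sin^2\bigl(\pi\sqrt2\,m_j\bigr)\geq c/|m|^2,
$$
where $c>0$ is a constant; the estimate is Liouville's inequality for
$\sqrt2$. A Fourier series defines a holomorphic function on $B$ if and only if
its coefficients decay faster than every exponential. Hence $\Delta$ is
bijective on $\cO_0$. Since $\Gamma$ acts trivially on $W$, it is also
bijective on $\cO_0\otimes W$.

Let $S\subset\Z[\Gamma]$ be the multiplicative set generated by the
$\pi$-conjugates of $\Delta$. Every element of $S$ is bijective on the
$\pi$-module $\cO_0\otimes W$. On the other hand, $\Gamma$ acts trivially on
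the homology of $\tilde X\simeq\tilde X_L\times\cN_\R$, since it moves only the
contractible factor. For $a<D$ we have $H_a(\tilde X',\Z)=H_a(\tilde X,\Z)$, so
these groups are annihilated by $\Delta$.

Thus (\ref{loc.lem}) applies to $X'$. It gives a complex $Q$ of dimension
$\leq D+1$ with $\pi_1(Q)=\pi$ such that $H^\bullet(Q,\cO_0\otimes W)=0$ and
$H^\bullet(Q,W)\cong H^\bullet(X',W)=\C$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main.thm} and \ref{tori.thm}]
For (\ref{main.thm}) take $l=0$, $k=8$ and $N=n-16\geq4$. For
(\ref{tori.thm}) take $k=16$ and $N=n-32-l\geq8$. In both cases $\dim Z=n$,
$N>D$ and $k=2(D+1)$. So (\ref{real.prop}) applies to the complex $Q$ given by
(\ref{acyclic.thm}). The spectral sequences show that the resulting manifold
$Y$ has trivial Dolbeault cohomology, and the tori are given by
(\ref{real.prop}.2). Since $Y$ has positive dimension and only constant
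holomorphic functions, it is not Stein.
\end{proof}

\section{Auxiliary results}

We first state the published results that were used above.

\begin{theorem}[{\cite[\S16]{BMS67}, \cite[Ch.IX]{Mar91}}]\label{margulis.thm}
Let $L$ be $\SL_m(\Z)$ or $\SL_m(\fo)$ with $m\geq3$. Then $H^1(L,J)=0$ for
every finite dimensional rational representation $J$ of $L$.
\end{theorem}

By the inflation--restriction sequence, this property passes to products and
to finite extensions. So it holds for the group $L$ of (\ref{model}). Applied
to $\Hom(J_1,J_2)$, it shows that all finite dimensional rational
representations of $L$ are semisimple.

\begin{theorem}[{\cite{Nom54}, \cite[Ch.VII]{Rag72}}]\label{nomizu.thm}
Let $\cN$ be a lattice in a simply connected nilpotent Lie group with
complexified Lie algebra $\fn$. Let $W$ be a finite dimensional, unipotent,
complex representation of this Lie group. Then the natural map
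$H^\bullet(\fn,W)\to H^\bullet(\cN,W)$ is an isomorphism.
\end{theorem}

The next statement is the Smale--Hirsch theorem, in its parametric and
relative form.

\begin{theorem}[{\cite{Hir59}, \cite{Phi67}}]\label{SH.thm}
Let $P=D^j\times D^{k-j}$ with $j<k$, and let $P_0\subset P$ be the product of
a closed collar of $\partial D^j$ with $D^{k-j}$. Let $f_t:P_0\to\R^k$ be a
continuous family of immersions parametrized by a CW complex. Assume that
$df_t$ extends to a continuous family of bundle isomorphisms
$\Phi_t:TP\to P\times\R^k$. Then $f_t$ extends to a continuous family of
immersions of $P$, whose differentials are homotopic to $\Phi_t$ relative
to $P_0$.
\end{theorem}

We also need two facts of classical invariant theory. We write $\mathbb S_\lambda$
for the Schur functor of a partition $\lambda$ and $\lambda'$ for the
transposed partition; see \cite{FH91}.

\begin{lemma}\label{fft.lem}
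Let $P=\C^N$, and let $J_1,J_2$ be finite dimensional vector spaces with
trivial $\GL(P)$-action. For $r\leq N$, products of contractions give an
isomorphism
$$
\Sym^r(J_1\otimes J_2)\to
\bigl(\ext^r(J_1\otimes P)\otimes\ext^r(J_2\otimes P^*)\bigr)^{\GL(P)} .
$$
\end{lemma}

\begin{proof}
The map is onto by the first fundamental theorem for $\GL(P)$. By Cauchy's
formulas, the target is the sum of the spaces
$\mathbb S_{\lambda'}J_1\otimes\mathbb S_{\lambda'}J_2$ over the partitions
$\lambda$ of $r$ with at most $N$ rows, and the source is the same sum over
all partitions of $r$. For $r\leq N$ the dimensions agree.
\end{proof}

\begin{lemma}\label{inv.lem}
Let $P$ be a complex vector space of dimension $m\geq3$.
\begin{enumerate}
\item $\ext^iP\otimes\Sym^jP$ has nonzero $\SL(P)$-invariants only if $(i,j)$
is $(0,0)$, $(m,0)$ or $(m-1,1)$. In the last two cases $\GL(P)$ acts on them
by the determinant.
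\item $\ext^\bullet(P\oplus P)\otimes\Sym^j(P\oplus P)$ has no nonzero
$\SL(P)$-invariants if $j>4$.
\end{enumerate}
\end{lemma}

\begin{proof}
An invariant in (1) is an isomorphism between the irreducible
$\SL(P)$-modules $\Sym^jP$ and $(\ext^iP)^*\cong\ext^{m-i}P$. This leaves the
three listed cases, and in the last two the total degree is $m$.

The $\SL(P)$-module $\ext^\bullet(P\oplus P)$ is self-dual, and its
constituents are the $\mathbb S_\lambda P$ where $\lambda$ has at most two
columns. The constituents of $\Sym^j(P\oplus P)$ are the $\mathbb S_\mu P$
where $\mu$ is a partition of $j$ with at most two rows. If two of these are
isomorphic, then $\lambda_i-\mu_i$ is independent of $i\leq m$. It is
nonnegative since $\mu_m=0$. So $\mu_1\leq2$ and $j\leq4$.
\end{proof}

\begin{say}[Coefficients]\label{coeff}
Let $X$ be a connected CW complex and let $C_\bullet$ be the cellular chain
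complex of its universal cover. Let $R$ be a finite dimensional, semisimple
quotient of the algebra $\Q[\pi_1(X)]$, and set
$H_a(X;R)=H_a(R\otimes_{\pi_1(X)}C_\bullet)$. For every $R$-module $J$ we have
$$
H^a(X,J)=\Hom_R\bigl(H_a(X;R),J\bigr).
$$
In particular, if $J$ is faithful, then $H^a(X,J)=0$ if and only if
$H_a(X;R)=0$. The same holds for the relative groups of a map $X'\to X$.
\end{say}

\begin{lemma}\label{trunc.lem}
Let $X$ and $R$ be as in (\ref{coeff}), with $X$ countable. Assume that
$H_d(X;R)=0$ for some $d\geq1$. Then there are a countable, connected complex
$X'$ of dimension $\leq d+1$ and a map $X'\to X$ such that
\begin{enumerate}
\item $H_a(X';R)=0$ for $a\geq d$ and $H_a(X,X';R)=0$ for $a\leq d$,
\item $\pi_1(X')\to\pi_1(X)$ is onto, and
\item if $d\geq2$, then $\pi_1(X')=\pi_1(X)$ and
$H_a(\tilde X',\Z)=H_a(\tilde X,\Z)$ for $a<d$.
\end{enumerate}
\end{lemma}

\begin{proof}
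Let $X_1$ be the wedge of the skeleton $X^{(d)}$ with countably infinitely
many $d$-spheres. Map it to $X$ by collapsing these spheres. Then
$$
H_d(X_1;R)=H_d(X^{(d)};R)\oplus R^{(\mathbb N)} .
$$
Every simple $R$-module occurs here with countably infinite multiplicity, so
this module is free.

Let $\Pi$ be the kernel of $\pi_d(X_1)\to\pi_d(X)$. Its elements lift to the
cover of $X_1$ induced by $\tilde X$, so there is a Hurewicz map
$\Pi\to H_d(X_1;R)$. The image is a $\Z[\pi_1(X)]$-submodule. It contains the
classes of the new spheres and of the attaching maps of the $(d+1)$-cells of
$X$. These generate $H_d(X_1;R)$ over $R$, because $H_d(X;R)=0$. Hence every
element of $H_d(X_1;R)$ has a nonzero integer multiple in the image.

So $H_d(X_1;R)$ has an $R$-basis that is represented by elements of $\Pi$.
Attach $(d+1)$-cells along these to get $X'$. The map to $X$ extends over the
new cells, and $H_d(X';R)=H_{d+1}(X';R)=0$. The homology in degrees $<d$, with
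any coefficients coming from $X$, is that of $X^{(d)}$ and hence that of $X$.
Together with $H_d(X;R)=0$, this gives all the assertions.
\end{proof}

The last lemma realizes the fiber of a localization by a CW complex, without
raising the dimension.

\begin{lemma}\label{loc.lem}
Let $X$ be a countable, connected complex of dimension $\leq d+1$, where
$d\geq3$. Let $\Gamma$ be a normal, free abelian subgroup of $\pi=\pi_1(X)$.
Let $S\subset\Z[\Gamma]\setminus\{0\}$ be a multiplicative set that is stable
under conjugation by $\pi$ and meets the augmentation ideal. Assume that
$S^{-1}H_a(\tilde X,\Z)=0$ for $a<d$.

Then there is a countable, connected complex $Q$ of dimension $\leq d+1$ with
$\pi_1(Q)=\pi$ such that, for every $\pi$-module $J$,
\begin{enumerate}
\item $H^\bullet(Q,J)=0$ if all elements of $S$ are bijective on $J$, and
\item $H^\bullet(Q,J)\cong H^\bullet(X,J)$ if $\Gamma$ acts trivially on $J$.
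\end{enumerate}
\end{lemma}

\begin{proof}
Set $A=\Z[\pi]$. Since $S$ is stable under conjugation,
$$
A_S=S^{-1}\Z[\Gamma]\otimes_{\Z[\Gamma]}A=A\otimes_{\Z[\Gamma]}S^{-1}\Z[\Gamma]
$$
is a ring, and $S^{-1}(-)=A_S\otimes_A(-)$ is an exact functor. As a left
$A$-module, $A_S$ is the direct limit of a sequence of copies of $A$. So it has
a free resolution
\begin{equation}\label{tel.eq}
0\to A^{(\mathbb N)}\to A^{(\mathbb N)}\to A_S\to0 .
\end{equation}
If $\Gamma$ acts trivially on $J$, then
\begin{equation}\label{ext.eq}
\Ext^\bullet_A(A_S,J)=\Ext^\bullet_{\Z[\Gamma]}(S^{-1}\Z[\Gamma],J)=0,
\end{equation}
since some element of $S$ is invertible on the first argument and zero on the
second.

We first construct the chain complex of $Q$. Let $C$ be the cellular chain
complex of $\tilde X$. The complex $S^{-1}C$ consists of free $A_S$-modules and
is exact in degrees $<d$. So it is homotopy equivalent to a complex of
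countably generated projective $A_S$-modules in degrees $d$ and $d+1$. After
adding the contractible complex $A_S^{(\mathbb N)}\to A_S^{(\mathbb N)}$, both
terms are free by Eilenberg's swindle. Resolve them using (\ref{tel.eq}). We
get a complex $P$ of countably generated free $A$-modules in degrees
$d,d+1,d+2$ and a quasi-isomorphism $P\to S^{-1}C$.

Up to homotopy, the natural map $C\to S^{-1}C$ lifts to a chain map
$f:C\to P$, and $S^{-1}f$ is a quasi-isomorphism. Set
$$
C'_a=C_a\oplus P_{a+1},\qquad \partial(c,p)=(\partial c,\ f(c)-\partial p).
$$
This is a complex of free $A$-modules in degrees $0,\dots,d+1$. The complex
$S^{-1}C'$ is acyclic, hence contractible. In case (1), $J$ is an
$A_S$-module, so $\Hom_A(C',J)$ is acyclic. In case (2), $\Hom_A(P,J)$ is
acyclic by (\ref{ext.eq}), so $\Hom_A(C,J)\to\Hom_A(C',J)$ is a
quasi-isomorphism.

It remains to realize $C'$ as the chain complex of a universal cover. Let
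$Q^{(d-1)}$ be the wedge of $X^{(d-1)}$ with one $(d-1)$-sphere for each basis
element of $P_d$. Since $d-1\geq2$, its fundamental group is $\pi$ and
$$
\pi_{d-1}(Q^{(d-1)})=\pi_{d-1}(X^{(d-1)})\oplus P_d .
$$
Let $\alpha:C_d=\pi_d(X^{(d)},X^{(d-1)})\to\pi_{d-1}(X^{(d-1)})$ be the
boundary map and define
$$
\alpha':C'_d\to\pi_{d-1}(Q^{(d-1)}),\qquad
\alpha'(c,p)=(\alpha(c),\ f(c)-\partial p).
$$
Attach one $d$-cell for each basis element of $C'_d$, along its image under
$\alpha'$. The resulting complex $Q^{(d)}$ has the required chain complex in
degrees $\leq d$, and there is an exact sequence
$$
\pi_d(Q^{(d)})\longrightarrow C'_d\stackrel{\alpha'}{\longrightarrow}
\pi_{d-1}(Q^{(d-1)}).
$$
We have $\alpha\partial=0$ on $C_{d+1}$ and $f$ is a chain map, so
$\alpha'\partial=0$ on $C'_{d+1}$. Thus the boundary of each basis element of
$C'_{d+1}$ lifts to $\pi_d(Q^{(d)})$. Attaching $(d+1)$-cells along these
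lifts gives $Q$.
\end{proof}

\end{document}
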